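\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Mahler functions and modular forms]{Algebraic independence of values of Mahler functions and modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Transcendence, algebraic independence, Mahler functions, Eisenstein series}
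\subjclass[2020]{Primary 11J85; Secondary 11J91, 11F11, 39A06}

\begin{abstract}
Let $f_1,\ldots,f_m$ be algebraically independent functions that solve a Mahler system over $\Qb(z)$. We prove that at every regular point $q$ of the punctured unit disc, algebraic or not, at least $m+3$ of the $m+4$ numbers $q$, $E_2(q)$, $E_4(q)$, $E_6(q)$, $f_1(q),\ldots,f_m(q)$ are algebraically independent. This contains Nesterenko's theorem on Eisenstein series and Nishioka's theorem on Mahler functions. It implies that $\pi$, $e^{\pi}$, $\Gamma(1/4)$ and $F(e^{-\pi})$ are algebraically independent for every irrational Mahler function $F(z)$ with algebraic coefficients. In particular, $\sum_{n\geqslant0}e^{-\pi 2^n}$ is transcendental. The proof is a counting argument based on modular equations, and it needs no criterion for algebraic independence.
\end{abstract}

\maketitle

\section{Introduction}

Let $k\geqslant2$ be an integer. In this paper, a {\em $k$-Mahler function} is a series $F(z)\in\Qb[[z]]$ that satisfies a relation
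$$a_0(z)F(z)+a_1(z)F(z^k)+\cdots+a_r(z)F(z^{k^r})=0$$
with $a_i(z)\in\Qb[z]$ and $a_0a_r\neq0$. Using companion matrices, any finite set of such functions can be placed among the coordinates of a vector $\bff=(f_1,\ldots,f_m)^T\in\Qb[[z]]^m$ satisfying
\begin{equation}\label{sys}
a(z)\,\bff(z^k)=B(z)\,\bff(z),\qquad a\neq0,\quad \det B\neq0,
\end{equation}
where $a$ and the entries of the matrix $B$ lie in $\Qb[z]$. The $f_i$ are meromorphic in the unit disc. We call a complex number $q$ with $0<|q|<1$ {\em regular} for \eqref{sys} if it is not a pole of any $f_i$ and $a(q^{k^i})\neq0$ for all $i\geqslant0$. Every transcendental point of the disc is regular.

As functions, these objects are well understood. A Mahler function is rational or transcendental \cite{Bez}, and the universal test of Bell and Coons \cite{BC} decides which. Adamczewski, Dreyfus and Hardouin \cite{ADH} showed that an irrational one satisfies no algebraic differential equation over $\C(z)$. Much of the interest of these results comes from their consequences for values. Extending the work of Mahler \cite{M29}, Nishioka \cite{Ni1} proved that
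$$\trdeg_\Q\Q(\bff(q))=\trdeg_{\C(z)}\C(z,\bff)$$
at every regular algebraic point $q$. There is now an extensive theory at algebraic points; see, for instance, \cite{AF17,AF26a,AF26b}.

Far less is known at transcendental points. There are lower bounds for transcendence degrees, beginning with Amou \cite{Am}. But a Mahler function takes algebraic values at many transcendental points, so a statement about one value must use some property of the point. To our knowledge, it has been open whether $\sum_{n\geqslant0}e^{-\pi2^n}$ is transcendental.

The property of $e^{-\pi}$ that we use is modular. Let $\bE=(E_2,E_4,E_6)$, where
$$E_2=1-24\sum_{l\geqslant1}\frac{lz^l}{1-z^l},\quad E_4=1+240\sum_{l\geqslant1}\frac{l^3z^l}{1-z^l},\quad E_6=1-504\sum_{l\geqslant1}\frac{l^5z^l}{1-z^l},$$
and set $\Delta=(E_4^3-E_6^2)/1728$ and $J=E_4^3/\Delta$. Barr\'e-Sirieix, Diaz, Gramain and Philibert \cite{BDGP} proved Mahler's conjecture that $q$ and $J(q)$ are never both algebraic. Nesterenko \cite{Ne} then proved that $\trdeg_\Q\Q(q,\bE(q))\geqslant3$ whenever $0<|q|<1$. Our main result says that the bounds of Nesterenko and Nishioka add up, at every point.

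\begin{theorem}\label{main}
Let $\bff\in\Qb[[z]]^m$ satisfy \eqref{sys} with coefficients in $\Qb[z]$, and let $q\in\C$ be regular. Then
$$\trdeg_\Q\Q\big(q,\bE(q),\bff(q)\big)\geqslant 3+\trdeg_{\C(z)}\C(z,\bff).$$
\end{theorem}

Thus evaluation at $q$ lowers the transcendence degree of $\Qb[z,\bE,\bff]$ by at most one. If that loss occurs among the modular values, then none can occur among the Mahler values.

\begin{corollary}\label{nome}
Suppose that $0<|q|<1$ and that $J(q)$ is algebraic. If the $k$-Mahler functions $F_1,\ldots,F_s$ are algebraically independent over $\C(z)$, then the numbers
$$q,\quad E_2(q),\quad \Delta(q),\quad F_1(q),\ \ldots,\ F_s(q)$$
are algebraically independent over $\Q$.
\end{corollary}

\begin{corollary}\label{pi}
For every irrational Mahler function $F(z)$, the numbers
$$\pi,\quad e^\pi,\quad \Gamma(1/4),\quad F(e^{-\pi}),\quad F'(e^{-\pi}),\quad F''(e^{-\pi}),\ \ldots$$
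are algebraically independent over $\Q$.
\end{corollary}

In this way a transcendence test for Mahler functions becomes a test for their values at the nome of any elliptic curve over $\Qb$. We record it in Figure \ref{Fig}.

\begin{figure}[h]
\noindent\rule{\textwidth}{1pt}
\begin{flushleft}
\textbf{Transcendence test for Mahler values at modular points.}

\vspace{-.15cm}
\rule{\textwidth}{1pt}

\vspace{.1cm}
The input is a Mahler function $F(z)\in\Qb[[z]]$ and a point $q$ with $0<|q|<1$ and $J(q)\in\Qb$, for example $q=e^{-\pi\sqrt r}$ with $r$ a positive rational number.
\begin{enumerate}
\item[Step 1.] Decide by the universal test of \cite{BC} whether $F(z)$ is rational.
\item[Step 2.] If it is, then $F(q)\in\Qb(q)$.
\item[Step 3.] If it is not, then $q$, $E_2(q)$, $\Delta(q)$, $F(q)$, $F'(q),\ldots$ are algebraically independent over $\Q$.
\end{enumerate}
\end{flushleft}
\noindent\rule{\textwidth}{1pt}
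\caption{A test for values at modular points.}
\label{Fig}
\end{figure}

The idea of the proof is as follows. Suppose that the transcendence degree drops by two at $q$, and let $n$ be a large power of $k$. The parts of the Eisenstein series supported on residue classes modulo $n$ are algebraic over $\C(\bE)$. Adjoining them enlarges the supply of functions at least as much as it enlarges the field of values. The pigeonhole principle then gives a nonzero power series that vanishes at $q$, has small coefficients, and is supported on one class modulo $n$. Since $|q|^n$ is tiny, the first term of such a series outweighs all the others at $q$, which is a contradiction.

Section \ref{sec2} collects what we need about the functions, including a multiplicity estimate. Section \ref{sec3} proves a more general form of Theorem \ref{main}, in which the coefficients of \eqref{sys} may involve Eisenstein series. Section \ref{sec4} deduces the corollaries and gives examples.

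\begin{remark}
Several ingredients have precedents. Modular equations were used to control values at powers of $q$ in \cite{BDGP}. Bounding a series from below by its first term goes back to Mahler \cite{M29}. Our multiplicity estimate follows the elimination strategy of Nesterenko, Nishioka and Zorin \cite{Ne,Ni2,Zo}, in a crude form that allows algebraic correspondences. Philippon's $K$-functions \cite{Ph} give a common framework for the modular and the Mahler settings. A proof of Nishioka's theorem without a criterion for algebraic independence was given by Adamczewski and Faverjon \cite{AF23}.
\end{remark}

\section{Modular equations, growth and vanishing}\label{sec2}

Let $\mathcal P$ be the algebraically closed field of formal Puiseux series over $\C$, with valuation $\ord$. The order of a vector is the least order of its coordinates. We write $\sigma$ for the automorphism $g(z)\mapsto g(z^k)$ of $\mathcal P$. We use Mahler's theorem \cite{M69} that $z,E_2,E_4,E_6$ are algebraically independent over $\C$. The letter $C$ denotes positive constants that may change from one occurrence to the next.

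We start with two classical facts about modular forms.

\begin{lemma}\label{mod}
{\rm (i)} For each $w\in\{2,4,6\}$ there are $\Psi_w^{+},\Psi_w^-\in\Q[X_2,X_4,X_6][Y]$, monic in $Y$, with
$$\Psi^+_w\big(\bE(z),E_w(z^k)\big)=0\quad\text{and}\quad\Psi^-_w\big(\bE(z^k),E_w(z)\big)=0.$$
They are isobaric when $X_2,X_4,X_6,Y$ have weights $2,4,6,w$.

{\rm (ii)} Let $n=k^j$ and $\mathcal T_n=\{\zeta z^{k^i}: 0\leqslant i\leqslant j,\ \zeta^{k^{j-i}}=1\}$. The field $\mathcal F_n$ generated over $\C$ by the series $E_w(y)$ with $y\in\mathcal T_n$ has degree at most $n^6$ over $\C(\bE)$.
\end{lemma}

\begin{proof}
View the $E_w$ as functions of $\tau$, where $z=e^{2\pi i\tau}$. If the map $\tau\mapsto\alpha\tau+\beta$ is given by an integer matrix of determinant $M>0$, then
\begin{equation}\label{forms}
\alpha E_2(\alpha\tau+\beta)-E_2(\tau),\qquad E_4(\alpha\tau+\beta),\qquad E_6(\alpha\tau+\beta)
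\end{equation}
are holomorphic modular forms for $\Gamma(M)$. The elementary symmetric functions of the $\mathrm{SL}_2(\Z)$-translates of such a form are isobaric polynomials in $E_4$ and $E_6$. Taking $\alpha=k^{\pm1}$ and $\beta=0$ gives (i) with complex coefficients. The identities in (i) are linear equations over $\Q$ for these coefficients, so they also have a rational solution.

Each $y\in\mathcal T_n$ corresponds to a map $\tau\mapsto(k^j\tau+b)/k^{j-i}$, whose determinant divides $n^2$. Dividing the forms \eqref{forms} by powers of $E_6/E_4$, we see that $\mathcal F_n$ lies in the compositum of $\C(\bE)$ and the field of modular functions for $\Gamma(n^2)$. The latter field has degree at most $n^6$ over $\C(J)$.
\end{proof}

Joining $y$ to $y^k$ makes $\mathcal T_n$ a tree, in which every vertex is within distance $2j$ of $z$. Lemma \ref{mod}(i) applies in both directions along each edge.

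Next we show that Mahler functions and Eisenstein series are independent as functions.

\begin{proposition}\label{disjoint}
If $\bff$ satisfies \eqref{sys} with coefficients in $\C[z]$, then
$$\trdeg_{\C(z)}\C(z,\bE,\bff)=3+\trdeg_{\C(z)}\C(z,\bff).$$
\end{proposition}

\begin{proof}
Let $\mathcal M$ be the algebraic closure of $\C(\bE)$ in $\mathcal P$. Then $\sigma\mathcal M=\mathcal M$ by Lemma \ref{mod}, and $z$ is transcendental over $\mathcal M$. Let $\bg$ be the vector of all monomials in $\bff$ up to a given degree. It satisfies $\sigma\bg=A\bg$ with $A$ invertible over $\C(z)$. Let $V$ be the space of row vectors $\bv$ over $\mathcal M(z)$ with $\bv\bg=0$. It suffices to show that $V$ has a basis over $\C(z)$.

Write the entries of the reduced echelon basis of $V$ in lowest terms, with monic denominators. Their coefficients generate over $\C$ the smallest field $\mathcal M_V$ between $\C$ and $\mathcal M$ such that $V$ has a basis over $\mathcal M_V(z)$. If $V'$ is the span of $\sigma V$, this description gives $\mathcal M_{V'}=\sigma\mathcal M_V$. On the other hand $V'A\subseteq V$, and the dimensions agree, so $V'A=V$. Hence $\sigma\mathcal M_V=\mathcal M_V$.

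Being finitely generated, $\mathcal M_V$ lies in $\C((z^{1/b}))$ for some $b$. It therefore lies in $\C((z^{k^i/b}))$ for every $i$, and so $\mathcal M_V=\C$.
\end{proof}

From now on we allow the coefficients of \eqref{sys} to lie in $\Qb[z,\bE]$. The {\em house} of an algebraic number is the largest modulus of its conjugates.

\begin{lemma}\label{growth}
Let $\bff\in\Qb[[z]]^m$ satisfy \eqref{sys} with coefficients in $\Qb[z,\bE]$. There are a number field $K$ and a series $p\in1+zK[[z]]$ with the following property. For every $X\geqslant2$, the coefficients of index at most $X$ of $p,pf_1,\ldots,pf_m$ lie in $K$, have a common denominator at most $X^C$, and have houses at most $\exp(C\log^2X)$.
\end{lemma}

\begin{proof}
Write $\det B=\beta z^\nu b(z)$ with $b(0)=1$, and put $p(z)=\prod_{i\geqslant0}b(z^{k^i})$. Multiplying \eqref{sys} by the adjugate of $B$ shows that $\bg=(p,pf_1,\ldots,pf_m)^T$ satisfies
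$$z^\nu\bg(z)=A(z)\bg(z^k),\qquad A=\beta^{-1}\operatorname{diag}(\det B,\ a\operatorname{adj}B).$$
In terms of Taylor coefficients,
$$\bg_l=\sum_{i\leqslant(l+\nu)/k}A_{l+\nu-ki}\,\bg_i.$$
The entries of the $A_l$ lie in one number field, have a common denominator, and have houses at most $(l+2)^C$. For $l>2\nu$, only indices $i\leqslant3l/4$ occur in the sum. So all coefficients lie in one number field. In passing from $3X/4$ to $X$, the denominator is multiplied by a fixed integer and the bound for the houses by $X^C$. The lemma follows by induction.
\end{proof}

In particular, $p$ and the $pf_i$ are holomorphic in the unit disc. So the $f_i$ are meromorphic there, and regular points can be defined as in the Introduction.

Our last preparation is a multiplicity estimate. Any polynomial bound is enough for us, and this keeps the proof short.

\begin{proposition}\label{mult}
Let $u_1,\ldots,u_r\in\C[[z]]$ be algebraically independent over $\C$, and suppose that each is algebraic over $\C(\sigma u_1,\ldots,\sigma u_r)$. Then there is a constant $C$ such that
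$$\ord\Phi(u_1,\ldots,u_r)\leqslant(2+\deg\Phi)^C$$
for every nonzero $\Phi\in\C[X_1,\ldots,X_r]$.
\end{proposition}

\begin{proof}
We use B\'ezout's inequality and two other standard facts \cite{He}: degrees do not increase under linear maps, and an irreducible variety $Z$ is the zero set of polynomials of degree at most $\deg Z$. We also use Koll\'ar's Nullstellensatz \cite{Ko}. It says that if an ideal of $\C[X_1,\ldots,X_r]$ is generated in degree at most $M$, with $M\geqslant3$, then it contains the $M^r$-th power of each element of its radical.

Put $\bu=(u_1,\ldots,u_r)$. For an irreducible variety $Z\subsetneq\mathbb A^r$ over $\C$, set
$$\omega(Z)=\max\Big\{0,\ \sup_{\bv\in Z(\mathcal P)}\ord(\bv-\bu)\Big\}.$$
If $\Phi$ vanishes on $Z$, then $\ord\Phi(\bu)\geqslant\omega(Z)$. In particular, $\omega(Z)$ is finite.

\medskip
{\em Claim. Suppose that some nonzero polynomials of degree at most $M$, with $M\geqslant3$, all have order at least $T>0$ at $\bu$. Then their common zero set has a component $Z$ with $\deg Z\leqslant M^r$ and $T\leqslant M^{2r}\omega(Z)$.}

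\medskip
The zero set contains $\bu(0)$, and the degrees of its components have sum at most $M^r$. For a component $Z$, choose a linear map $\pi:\mathbb A^r\to\mathbb A^{\dim Z}$ that is finite on $Z$. Let $\bv_1,\ldots,\bv_h$ be the points of $Z(\mathcal P)$ above $\pi(\bu)$. Choose a linear form $\ell$ over $\C$ with $\ord\ell(\bu-\bv_i)=\ord(\bu-\bv_i)$ for all $i$. The image of $Z$ under $(\pi,\ell)$ is a hypersurface, with an equation that is monic of degree at most $\deg Z$ in the last variable. Let $\Phi_Z$ be the pullback of this equation. It vanishes on $Z$, and $\Phi_Z(\bu)$ is a product of at most $\deg Z$ factors $\ell(\bu-\bv_i)$. Thus $\ord\Phi_Z(\bu)\leqslant\omega(Z)\deg Z$. The $M^r$-th power of $\prod_Z\Phi_Z$ lies in the ideal of the given polynomials, so $T\leqslant M^r\sum_Z\omega(Z)\deg Z$. This proves the claim.

\medskip
By the claim, it suffices to prove that $\omega(Z)\leqslant(2\deg Z)^C$ for all $Z$. Choose $G_i\in\C[\mathbf X,Y]$ and $c_0\geqslant0$ with
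$$G_i(\sigma\bu,u_i)=0,\qquad\ord\,\partial_YG_i(\sigma\bu,u_i)\leqslant c_0\qquad(1\leqslant i\leqslant r).$$
Put $c=\max\{2c_0+3,\prod_i\deg G_i\}$, and suppose that $\omega(Z)>c$.

Take $\bv\in Z(\mathcal P)$ with $T:=\ord(\bv-\bu)>\omega(Z)-1$. At $Y=u_i$, the polynomial $G_i(\sigma\bv,Y)$ has order at least $kT$ and its derivative has order at most $c_0$. Considering the logarithmic derivative, we find a root $v_i'\in\mathcal P$ with
$$\ord(v_i'-u_i)\geqslant kT-c_0>\omega(Z).$$
This root is simple, because $\omega(Z)>c_0$.

As $Z$ is defined over $\C$, we have $\sigma\bv\in Z(\mathcal P)$. So $(\sigma\bv,\bv')$ lies on a component $W$ of the subset of $Z\times\mathbb A^r$ defined by the equations $G_i(\mathbf X,Y_i)=0$. No $\partial_YG_i(\mathbf X,Y_i)$ vanishes identically on $W$, so $\dim W\leqslant\dim Z$. The closure $Z'$ of the second projection of $W$ therefore satisfies
$$\dim Z'\leqslant\dim Z,\qquad\deg Z'\leqslant c\deg Z,\qquad\omega(Z')>\omega(Z).$$
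In particular, $Z'$ does not contain $Z$. Now apply the claim to the equations of $Z$ together with those of $Z'$. It gives an irreducible $Z''\subsetneq Z$ with
$$\deg Z''\leqslant(c\deg Z)^r\qquad\text{and}\qquad\omega(Z)\leqslant(c\deg Z)^{2r}\omega(Z'').$$
This is impossible when $Z$ is a point, so points have $\omega(Z)\leqslant c$. The required bound follows by induction on $\dim Z$.
\end{proof}

\section{Algebraic independence at an arbitrary point}\label{sec3}

By Proposition \ref{disjoint}, Theorem \ref{main} is a special case of the following result.

\begin{theorem}\label{general}
Let $\bff\in\Qb[[z]]^m$ satisfy \eqref{sys} with coefficients in $\Qb[z,\bE]$, and let $q\in\C$ be regular. Then
$$\trdeg_\Q\Q\big(q,\bE(q),\bff(q)\big)\geqslant\trdeg_{\C(z)}\C(z,\bE,\bff).$$
\end{theorem}

We fix notation for the whole section. Call the left-hand side $t$ and the right-hand side $d$. Number the $f_i$ so that $f_1,\ldots,f_s$ is a transcendence basis of $\C(z,\bE,\bff)$ over $\C(z,\bE)$. Then $d=s+3$. By Lemma \ref{mod} and \eqref{sys}, the vector
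$$\bu=(z,E_2,E_4,E_6,f_1,\ldots,f_s)$$
satisfies the hypotheses of Proposition \ref{mult}. Take $K$ and $p$ as in Lemma \ref{growth}, with $K$ so large that the coefficients of \eqref{sys} lie in $K[z,\bE]$.

Let $j$ be a large integer, and set
$$n=k^j,\qquad D=\lceil n^{2/3}\rceil,\qquad N=[\mathcal F_n:\C(\bE)]\leqslant n^6.$$
Constants may depend on the system, on $\bff$ and on $q$, but not on $j$.

The {\em sections} of a series $g=\sum g_lz^l$ are the series
\begin{equation}\label{section}
\sum_{l\equiv\rho\ (\mathrm{mod}\ n)}g_lz^l=\frac1n\sum_{\zeta^n=1}\zeta^{-\rho}g(\zeta z)\qquad(0\leqslant\rho<n).
\end{equation}
Let $\mathcal S\subset\Z[[z]]$ be the set of sections of the series $E_w(z^{k^i})$, for $w\in\{2,4,6\}$ and $0\leqslant i\leqslant j$. By \eqref{section} and Fourier inversion, $\mathcal S$ spans the same $\C$-vector space as the series $E_w(y)$ with $y\in\mathcal T_n$.

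An {\em admissible monomial} is a product of $z^l$, where $0\leqslant l<nD$, and at most $D$ factors from $\mathcal S\cup\{f_1(z^n),\ldots,f_s(z^n)\}$. The exponents in the expansion of an admissible monomial lie in a single class modulo $n$.

We shall twice use the following observation about fields.
\begin{itemize}
\item[$(*)$] Suppose that $L'=L(y_1,\ldots,y_h)$ and that each $y_i$ has degree at most $c$ over $L(y_1,\ldots,y_{i-1})$. Then $L'$ has an $L$-basis of monomials in the $y_i$ of degree at most $c\log_2[L':L]$.
\end{itemize}
Indeed, at most $\log_2[L':L]$ steps of the tower are nontrivial.

We first count functions.

\begin{lemma}\label{functions}
There is a constant $c_1>0$ such that, for large $j$, there are $U=\lceil c_1ND^{d+1}\rceil$ linearly independent admissible monomials $M_1,\ldots,M_U$ whose exponents all lie in the same class modulo $n$.
\end{lemma}

\begin{proof}
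List the series $E_w(y)$ in order of the distance from $y$ to $z$ in $\mathcal T_n$. By Lemma \ref{mod} and $(*)$, the field $\mathcal F_n$ has a basis $b_1,\ldots,b_N$ over $\C(\bE)$ consisting of monomials of degree at most $Cj\leqslant D/2$ in these series.

The coordinates of $\bu(z^n)$ are algebraically independent, and $\mathcal F_n$ is algebraic over $\C(\bE(z^n))$. So $z,f_1(z^n),\ldots,f_s(z^n)$ are algebraically independent over $\mathcal F_n$. Consider the products $z^lb_i\mu$, where $0\leqslant l<nD$ and $\mu$ is a monomial of degree at most $D/2$ in the $d$ series $E_2,E_4,E_6,f_1(z^n),\ldots,f_s(z^n)$. These products are linearly independent over $\C$, and they lie in the span of the admissible monomials. That span therefore has dimension at least $nD\cdot N\cdot(D/2)^d/d!$. One of the $n$ residue classes accounts for at least a proportion $1/n$ of it.
\end{proof}

We now count values. It is essential that the factor $N$ occurs here to the same power as in Lemma \ref{functions}.

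\begin{lemma}\label{values}
As the integers $x_i$ range over $0\leqslant x_i<2^D$, the sum $\sum_{i=1}^Ux_iM_i(q)$ takes at most
$$\exp\big(CN\cdot nD\cdot(j^2D)^t\big)$$
distinct values.
\end{lemma}

\begin{proof}
Let $\Xi_0$ be the set of values at $z=q$ of the series $E_w(y)$ with $y\in\mathcal T_n$. Define
$$K_0=K\big(q,\bE(q),\bff(q)\big),\qquad K_1=K_0\big(g(q):g\in\mathcal S\big),\qquad K_2=K_1(e^{2\pi i/n}).$$
Then $K_2=K_0(e^{2\pi i/n},\Xi_0)$. A series is the sum of its sections, so $K_1$ contains $E_w(q^{k^i})$ for $i\leqslant j$. Since $q$ is regular, \eqref{sys} shows that $\bff$ is holomorphic at $q^n$ and that $\bff(q^n)\in K_1^m$. Thus the set $\Xi$ of values to be counted lies in $K_1$.

\medskip
{\em Step 1: the degree of $K_1$.} We claim that
\begin{equation}\label{degree}
[K_1:K_0]\leqslant N.
\end{equation}
By the primitive element theorem, $K_1=K_0(g(q))$ for some $\Q$-linear combination $g$ of elements of $\mathcal S$. By Lemma \ref{mod}(i), $g$ is integral over the polynomial ring $\C[\bE]$. As $g\in\mathcal F_n$, it satisfies a monic equation of degree at most $N$ over $\C[\bE]$. Since $g$ and the $E_w$ have rational Taylor coefficients, there is such an equation over $\Q[\bE]$. Evaluating it at $q$ gives \eqref{degree}.

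\medskip
{\em Step 2: a notion of size.} Fix a transcendence basis $\theta=(\theta_1,\ldots,\theta_t)$ of $K_0$, with $\theta_1=q$ if $q$ is transcendental. Let $\mathcal O$ be the integral closure of $\Z[\theta]$ in $K_2$. For a ring homomorphism $\phi:\mathcal O\to\C$, put
$$\|\phi\|=e\cdot\max\{1,|\phi(\theta_1)|,\ldots,|\phi(\theta_t)|\},\qquad
\|\phi\|_q=\begin{cases}\max\{1,|\phi(q)|\}&\text{if }q\notin\Qb,\\ e&\text{if }q\in\Qb.\end{cases}$$
We say that a finite subset of $K_2$ has {\em type} $(L,H)$ if it has a nonzero denominator $\delta$ with the following property: whenever $\eta=\delta$, or $\eta=\delta\xi$ with $\xi$ in the set, we have
$$\eta\in\mathcal O\qquad\text{and}\qquad|\phi(\eta)|\leqslant\|\phi\|_q^L\,\|\phi\|^H\quad\text{for all }\phi.$$
The following rules are immediate from the definition.
\begin{itemize}
\item A fixed finite subset of $K_0$ has type $(0,C)$. The set $\{q\}$ has type $(C,0)$, and the set of $n$-th roots of unity has type $(0,0)$.
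\item Types add when one takes the union or the set of products of two sets.
\item If a set has type $(L,H)$, then its monomials of degree at most $D$ form a set of type $(DL,DH)$.
\item If a set has type $(L,H)$, then the sums of at most $e^h$ of its elements, with repetitions allowed, form a set of type $(L,H+h)$. This remains true if the sums are all divided by one positive integer not exceeding $e^h$.
\end{itemize}

\medskip
{\em Step 3: the type of $\Xi$.} Let $c$ be a common denominator of the coefficients of the $\Psi^\pm_w$. Let $(\xi_w)$ and $(\xi'_w)$ be the triples in $\Xi_0$ attached to adjacent vertices of $\mathcal T_n$. Suppose that $\delta\in\mathcal O$ is nonzero and that $\delta^w\xi_w\in\mathcal O$ for $w=2,4,6$. The $\Psi^\pm_w$ are monic and isobaric, so $(c\delta)^w\xi'_w\in\mathcal O$ and
$$\max_w\big|\phi\big((c\delta)^w\xi'_w\big)\big|^{1/w}\leqslant C\max_w\big|\phi(\delta^w\xi_w)\big|^{1/w}.$$
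Start at the vertex $z$ with a fixed nonzero $\delta_0\in\Z[\theta]$ for which the $\delta_0^wE_w(q)$ are integral over $\Z[\theta]$. Every vertex is reached in at most $2j$ steps. Hence $\Xi_0$ has type $(0,Cj)$, with denominator $(c^{2j}\delta_0)^6$. By \eqref{section}, the set $\{g(q):g\in\mathcal S\}$ also has type $(0,Cj)$.

It follows that, for $i<j$, the set consisting of $a(q^{k^i})$ and the entries of $B(q^{k^i})$ has type $(Ck^i,Cj)$, say with denominator $\delta_i$. We have
$$\bff(q^{k^{i+1}})=\frac{\delta_iB(q^{k^i})\,\bff(q^{k^i})}{\delta_i\,a(q^{k^i})}.$$
Suppose that the coordinates of $\bff(q^{k^i})$ have type $(L,H)$ with denominator $\delta$. Then those of $\bff(q^{k^{i+1}})$ have type $(L+Ck^i,H+Cj)$, with the nonzero denominator $\delta\delta_ia(q^{k^i})$. So the coordinates of $\bff(q^n)$ have type $(Cn,Cj^2)$.

Since $U\leqslant n^C$, the rules now show that $\Xi$ has type $(L,H)$ with
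$$L=CnD\qquad\text{and}\qquad H=Cj^2D.$$
We may assume that $L\geqslant H\geqslant\log[K_2:\Q(\theta)]$.

By $(*)$ and \eqref{degree}, the field $K_2$ is spanned over $K_0(e^{2\pi i/n})$ by monomials of degree at most $Cj$ in $\Xi_0$. Multiplying these by the $n$-th roots of unity and by a fixed basis of $K_0$ over $\Q(\theta)$, we obtain a set $\mathcal B$ that spans $K_2$ over $\Q(\theta)$. It has type $(0,Cj^2)$, so we may assume that it has type $(L,H)$.

\medskip
{\em Step 4: counting.} Let $\delta$ and $\delta'$ be the denominators of $\Xi$ and $\mathcal B$. The $\Q(\theta)$-linear forms
$$\xi\longmapsto\Tr_{K_2/\Q(\theta)}(\delta\xi\cdot\delta'b)\qquad(b\in\mathcal B)$$
separate the points of $K_2$. So some $[K_1:\Q(\theta)]\leqslant CN$ of them separate the points of $K_1$.

For $\xi\in\Xi$, each of these traces is a polynomial $P\in\Z[\theta]$. Any evaluation $\Z[\theta]\to\C$ extends to the integral closure of $\Z[\theta]$ in a Galois closure of $K_2$. Hence the value of $P$ at a point of $\C^t$ is a sum of $[K_2:\Q(\theta)]$ numbers $\phi(\delta\xi\delta'b)$, where each $\phi$ sends $\theta$ to that point. Its modulus is therefore at most $\|\phi\|_q^{2L}\|\phi\|^{3H}$.

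We apply Cauchy's inequalities. If $q$ is transcendental, then $P$ has degree at most $5L$ in $\theta_1$, degree at most $3H$ in each other variable, and coefficients bounded by $e^{3H}$. If $q$ is algebraic, then $P$ has degree at most $3H$ in each variable and coefficients bounded by $e^{5L}$. In both cases there are at most $\exp(CLH^t)$ possibilities for $P$. Thus $\Xi$ has at most $\exp(CNLH^t)$ elements, as required.
\end{proof}

On the other hand, small combinations of the $M_i$ cannot vanish at $q$.

\begin{lemma}\label{nonzero}
Let $j$ be large, and let $G=\sum_{i=1}^Ux_iM_i$, where the $x_i$ are integers, not all zero, with $|x_i|<2^D$. Then $G(q)\neq0$.
\end{lemma}

\begin{proof}
The series $G$ is nonzero by Lemma \ref{functions}. We first show that its order $T$ is at most $n^C$.

The ring $\mathcal R=\C[\bu(z^n)]$ is a polynomial ring, and $G$ is integral over it by Lemma \ref{mod}(i). The same lemma gives $[\mathcal F_n:\C(\bE(z^n))]\leqslant C^jN$. So $G$ lies in the field $\mathcal F_n(z,f_1(z^n),\ldots,f_s(z^n))$, which has degree at most $nC^jN\leqslant n^C$ over the fraction field of $\mathcal R$.

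Extend the nonarchimedean absolute value $e^{\deg}$ from $\mathcal R$ to this field in any way. Then $|z^n|=|f_i(z^n)|=e$ for $i\leqslant s$. Since the $\Psi^\pm_w$ are monic and isobaric, induction along $\mathcal T_n$, starting at $z^n$, gives $|E_w(y)|\leqslant e^{w/2}$ for all $y\in\mathcal T_n$. Hence $|G|\leqslant e^{4D}$.

It follows that the constant term of the minimal polynomial of $G$ is $\Phi(\bu(z^n))$ for a nonzero polynomial $\Phi$ of degree at most $n^C$. This constant term is divisible by $G$ in $\C[[z]]$. Proposition \ref{mult} now gives
$$T\leqslant n\ord\Phi(\bu)\leqslant n^C.$$

All exponents of $G$ lie in one class modulo $n$, so we can write
$$p(z^n)^DG(z)=\sum_{i\geqslant0}h_iz^{T+in},\qquad h_i\in K,\quad h_0\neq0.$$
Each $p(z^n)^DM_i$ is the product of a power of $z$, at most $D$ elements of $\mathcal S$, and exactly $D$ of the series $p(z^n),(pf_1)(z^n),\ldots,(pf_s)(z^n)$. The coefficient of $z^l$ in an element of $\mathcal S$ is an integer of modulus at most $(l+2)^C$. So by Lemma \ref{growth}, for $X\geqslant2$ the coefficients of $p(z^n)^DG(z)$ of index at most $X$ have a common denominator at most $X^{CD}$ and houses at most $\exp(CD\log^2X)$.

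Taking the norm of $h_0$ from $K$ to $\Q$ and using $T\leqslant n^C$, we obtain
$$|h_0|\geqslant\exp(-CD\log^2n),\qquad |h_i|\leqslant\exp(CiD\log^2n)\quad(i\geqslant1).$$
Now $D\log^2n=o(n)$. So for large $j$ and all $i\geqslant1$,
$$\frac{|h_iq^{in}|}{|h_0|}\leqslant\big(\exp(CD\log^2n)\,|q|^n\big)^i\leqslant3^{-i}.$$
Thus $|p(q^n)^DG(q)|\geqslant\frac12|h_0|\,|q|^T>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $j$ be large. By Lemma \ref{nonzero}, the $2^{DU}$ sums in Lemma \ref{values} are all distinct. Taking logarithms, we get
$$ND^{d+2}\leqslant CN\cdot nD\cdot(j^2D)^t,$$
that is, $D^{d+1-t}\leqslant Cnj^{2t}$. If $t\leqslant d-1$, this gives $n^{4/3}\leqslant Cnj^{2t}$. Since $n=k^j$, that is false for large $j$. Hence $t\geqslant d$.
\end{proof}

\section{Applications, examples and remarks}\label{sec4}

We first prove the two corollaries. Together with \cite{ADH}, Corollary \ref{nome} also justifies the test in Figure \ref{Fig}.

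\begin{proof}[Proof of Corollary \ref{nome}]
Since $E_4^3=J\Delta$ and $E_6^2=(J-1728)\Delta$, the numbers $E_4(q)$ and $E_6(q)$ are algebraic over $\Q(\Delta(q))$. Theorem \ref{main} with $\bff=(1)$ then shows that $q$ is transcendental.

Choose a system \eqref{sys} over $\Qb[z]$ with a solution $\bff$ that has $F_1,\ldots,F_s$ among its coordinates. The zeros of $a$ and the poles of $\bff$ are algebraic, so $q$ is regular. Put $r=\trdeg_{\C(z)}\C(z,\bff)$. The domain $\Qb[z,\bff]$ has dimension $r+1$. Let $R$ be its image under evaluation at $q$. By Theorem \ref{main}, the ring $R[E_2(q),\Delta(q)]$ has transcendence degree at least $r+3$. Therefore $R$ has transcendence degree $r+1$, so evaluation is injective, and $E_2(q)$ and $\Delta(q)$ are algebraically independent over $R$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pi}]
The derivatives of a $k$-Mahler function are $k$-Mahler functions. By \cite{ADH}, the functions $F,F',F'',\ldots$ are algebraically independent over $\C(z)$. Since $J(e^{-\pi})=66^3$, Corollary \ref{nome} applies at $q=e^{-\pi}$. Recall the classical values
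$$E_2(e^{-2\pi})=\frac3\pi,\qquad E_4(e^{-2\pi})=\frac{3\,\Gamma(1/4)^8}{(2\pi)^6},\qquad E_6(e^{-2\pi})=0.$$
With Lemma \ref{mod}(i) for $k=2$, they show that $\Q(E_2(q),\Delta(q))$ and $\Q(\pi,\Gamma(1/4))$ have the same algebraic closure.
\end{proof}

The same reasoning works with the two families exchanged.

\begin{corollary}\label{reverse}
Let $F(z)$ be an irrational Mahler function, and let $q$ be a transcendental point of the unit disc at which $F(q)$ is algebraic over $\Q(q)$. Then $q$, $E_2(q)$, $E_4(q)$ and $E_6(q)$ are algebraically independent over $\Q$.
\end{corollary}

\begin{proof}
Define $r$ and $R$ as in the proof of Corollary \ref{nome}, for a system containing $F$. As $F$ is transcendental over $\C(z)$, evaluation at $q$ is not injective. So $R$ has transcendence degree at most $r$. By Theorem \ref{main}, the three numbers $E_w(q)$ are algebraically independent over $R$, which contains $q$.
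\end{proof}

\begin{example}
The series $\sum_{n\geqslant0}z^{2^n}$ and $\prod_{n\geqslant0}(1-z^{2^n})$ are irrational $2$-Mahler functions. Hence each of the numbers
$$\sum_{n\geqslant0}e^{-\pi2^n}\qquad\text{and}\qquad\prod_{n\geqslant0}\big(1-e^{-\pi2^n}\big)$$
is transcendental over $\Q(\pi,e^\pi,\Gamma(1/4))$. The same holds for $\sum_{n\geqslant0}c_ne^{-\pi n}$ whenever $(c_n)$ is an automatic sequence of algebraic numbers that is not eventually periodic. This covers the Rudin--Shapiro and Baum--Sweet sequences treated in \cite{BC}.
\end{example}

\begin{example}
Both outcomes of the test occur for the pair
$$F_\pm(z)=\sum_{n\geqslant0}\frac{2z^{2^n}}{1\pm z^{2^{n+1}}}.$$
The function $F_-$ equals $2z/(1-z)$, so
$$\sum_{n\geqslant0}\frac1{\sinh(2^n\pi)}=\frac2{e^\pi-1}.$$
In contrast, $F_+(z)-F_+(z^2)$ tends to $1$ as $z\to1^-$. For a rational function this difference would tend to $0$ or be unbounded, so $F_+$ is irrational. Therefore
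$$\pi,\qquad e^\pi,\qquad\Gamma(1/4),\qquad\sum_{n\geqslant0}\frac1{\cosh(2^n\pi)}$$
are algebraically independent.
\end{example}

\begin{example}
Let $(t_n)$ be the Thue--Morse sequence on $\{0,1\}$. The Komornik--Loreti constant $\beta=1.787\ldots$ is the real number $\beta>1$ with $\sum_{n\geqslant1}t_n\beta^{-n}=1$. Allouche and Cosnard \cite{AC} proved that it is transcendental. By Corollary \ref{reverse}, the four numbers $\beta$, $E_2(1/\beta)$, $E_4(1/\beta)$ and $E_6(1/\beta)$ are algebraically independent.
\end{example}

\begin{remark}
The bound in Theorem \ref{main} is best possible, since equality holds whenever $q$ or $J(q)$ is algebraic. Regularity cannot be dropped. For instance, the transcendental function $\prod_{n\geqslant0}(1-2z^{2^n})$ vanishes at $q=1/2$.
\end{remark}

\begin{remark}
Taking $\bff=(1)$ in Theorem \ref{main} gives Nesterenko's theorem, and taking $q$ algebraic gives Nishioka's. Neither was used above. In particular, Sections \ref{sec2} and \ref{sec3} contain a proof of the algebraic independence of $\pi$, $e^\pi$ and $\Gamma(1/4)$ in which modular equations take the place of Ramanujan's differential equations.
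\end{remark}

\begin{thebibliography}{99}

\bibitem{ADH} B.~Adamczewski, T.~Dreyfus and C.~Hardouin, \emph{Hypertranscendence and linear difference equations}, J. Amer. Math. Soc. \textbf{34} (2021), 475--503.

\bibitem{AF17} B.~Adamczewski and C.~Faverjon, \emph{M\'ethode de Mahler: relations lin\'eaires, transcendance et applications aux nombres automatiques}, Proc. London Math. Soc. \textbf{115} (2017), 55--90.

\bibitem{AF23} B.~Adamczewski and C.~Faverjon, \emph{A new proof of Nishioka's theorem in Mahler's method}, C. R. Math. Acad. Sci. Paris \textbf{361} (2023), 1011--1028.

\bibitem{AF26a} B.~Adamczewski and C.~Faverjon, \emph{A Liouville-type inequality for values of Mahler $M$-functions}, arXiv:2604.08208.

\bibitem{AF26b} B.~Adamczewski and C.~Faverjon, \emph{Linear disjointness and values of Mahler $M$-functions}, arXiv:2611.12396.

\bibitem{AC} J.-P.~Allouche and M.~Cosnard, \emph{The Komornik--Loreti constant is transcendental}, Amer. Math. Monthly \textbf{107} (2000), 448--449.

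\bibitem{Am} M.~Amou, \emph{Algebraic independence of the values of certain functions at a transcendental number}, Acta Arith. \textbf{59} (1991), 71--82.

\bibitem{BDGP} K.~Barr\'e-Sirieix, G.~Diaz, F.~Gramain and G.~Philibert, \emph{Une preuve de la conjecture de Mahler--Manin}, Invent. Math. \textbf{124} (1996), 1--9.

\bibitem{BC} J.~P.~Bell and M.~Coons, \emph{Transcendence tests for Mahler functions}, Proc. Amer. Math. Soc. \textbf{145} (2017), 1061--1070.

\bibitem{Bez} J.-P.~B\'ezivin, \emph{Sur une classe d'\'equations fonctionnelles non lin\'eaires}, Funkcial. Ekvac. \textbf{37} (1994), 263--271.

\bibitem{He} J.~Heintz, \emph{Definability and fast quantifier elimination in algebraically closed fields}, Theoret. Comput. Sci. \textbf{24} (1983), 239--277.

\bibitem{Ko} J.~Koll\'ar, \emph{Sharp effective Nullstellensatz}, J. Amer. Math. Soc. \textbf{1} (1988), 963--975.

\bibitem{M29} K.~Mahler, \emph{Arithmetische Eigenschaften der L\"osungen einer Klasse von Funktionalgleichungen}, Math. Ann. \textbf{101} (1929), 342--366.

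\bibitem{M69} K.~Mahler, \emph{On algebraic differential equations satisfied by automorphic functions}, J. Austral. Math. Soc. \textbf{10} (1969), 445--450.

\bibitem{Ne} Yu.~V.~Nesterenko, \emph{Modular functions and transcendence questions}, Sb. Math. \textbf{187} (1996), 1319--1348.

\bibitem{Ni1} Ku.~Nishioka, \emph{New approach in Mahler's method}, J. Reine Angew. Math. \textbf{407} (1990), 202--219.

\bibitem{Ni2} Ku.~Nishioka, \emph{On an estimate for the orders of zeros of Mahler type functions}, Acta Arith. \textbf{56} (1990), 249--256.

\bibitem{Ph} P.~Philippon, \emph{Ind\'ependance alg\'ebrique et $K$-fonctions}, J. Reine Angew. Math. \textbf{497} (1998), 1--15.

\bibitem{Zo} E.~Zorin, \emph{Zero order estimates for analytic functions}, Int. J. Number Theory \textbf{9} (2013), 333--392.

\end{thebibliography}

\end{document}
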